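# Beating Factor 2 for Metric TSP Takes Between $n^{5/4}$ and $n^{3/2}$ Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimating the cost of metric TSP from distance queries. We show that no near-linear algorithm beats factor 2: every fixed factor below 2 requires $n^{5/4-o(1)}$ queries. We also give a better-than-2 estimator for arbitrary metrics with $\tilde O(n^{3/2})$ queries and time, improving the recent $O(n^{2-\varepsilon})$ bound of Azarmehr and Behnezhad.

## 1. Introduction

An algorithm knows an $n$-point set $V$ and may query a metric $d$ on it. A *$c$-estimator* outputs, with probability at least $2/3$, a number in $[\mathrm{TSP},\,c\cdot\mathrm{TSP}]$.

**Previous results.**

- Czumaj and Sohler [CS] estimate the weight of a minimum spanning tree (MST) within $1+\varepsilon$ in $\tilde O(n)$ time. This gives a $(2+\varepsilon)$-estimator.
- For graphic metrics and $\{1,2\}$-metrics, $\tilde O(n)$ queries suffice to beat 2 [CKK, BRRS].
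- Chen, Khanna and Tan [CKT] beat 2 with $\tilde O(n^{3/2})$ queries if an MST is given, or if distances are integers and some MST has only unit edges.
- For general metrics, Azarmehr and Behnezhad [AB] recently beat 2 with $O(n^{2-\varepsilon})$ queries, for some constant $\varepsilon>0$. This resolved Problem 71 on sublinear.info.
- Some factor $1+\varepsilon_0$ requires $\Omega(n^2)$ queries [CKK]. For factors close to 2, we know of no earlier superlinear lower bound.

This left open whether factor 2 can be beaten in near-linear time, as it can for graphic metrics and $\{1,2\}$-metrics. It cannot.

**Theorem 1.** For all fixed $\eta\in(0,1)$ and $\gamma>0$, every $(2-\eta)$-estimator makes $\Omega(n^{5/4-\gamma})$ queries. This holds even if all distances lie in $\{n^{-2},1,2\}$.

We also improve the upper bound of [AB], matching the exponent of [CKT] without either of its assumptions.

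**Theorem 2.** For an absolute constant $\delta>0$, there is a $(2-\delta)$-estimator for arbitrary metrics that uses $\tilde O(n^{3/2})$ queries and time.

Time is measured with unit-cost arithmetic and random sampling. The exact exponent remains open.

**Sources of the ideas.** Both proofs build on the work of Mahabadi, Roghani, Tarnawski and Vakilian [MRTV] on Steiner tree.

Their lower bound separates hiding from the cost gap by using moment-matched distributions with very different supports. It removes the information in negative answers by first *proposing* objects and then *retaining* them. We use these ideas to hide how many distinct locations a group of points occupies. Moment matching for support size goes back to [RRSS], and hiding useful edges among decoys to [PR].

The algorithm takes from [MRTV] the use of inverse-density sampling to obtain a random cluster for $\tilde O(n)$ queries. Splitting the MST into a skeleton and hanging parts follows [CKT, AB]. Using the cut LP and vertex covers in this setting follows [AB]. Other credits appear where they are used.

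Throughout, $n$ is sufficiently large. Sections 2 and 3 are independent and have separate notation.

## 2. The lower bound

### 2.1 Moment-matched partitions

**Lemma 3.** For every integer $s\ge1$ and every $\alpha>0$, there is a finite set of *slots* with two partitions into *sites*: a *fine* one with $a$ sites and a *coarse* one with at most $\alpha a$ sites. If at most $s$ points choose slots independently and uniformly, their partition by site has the same law in both cases.

*Proof.* We use the interpolation nodes of [MRTV]. For an integer $B\ge2$, let $x_0=0$, let $x_i=B^{i-1}$ for $1\le i\le s+1$, and let $c_i=\prod_{j\ne i}|x_i-x_j|^{-1}$. Lagrange interpolation gives
$$\sum_i(-1)^ic_ix_i^r=0\qquad(0\le r\le s).\tag{1}$$
For $i\ge2$ we have $c_i/c_0=\Theta(B^{-i(i-1)/2})$. Choose $B$ so that $\sum_{i\ge2}c_i\le\alpha c_0$, and scale the $c_i$ to integers.

The fine partition has $c_i$ sites of size $x_i$ for each odd $i$. The coarse partition has the same for each even $i\ge2$. The case $r=0$ of (1) gives $a\ge c_0$, and $r=1$ shows that the numbers of slots agree.

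By (1), any $r\le s$ given points share a site with the same probability in both cases. By independence, the same holds for the event that each class of a given partition of the points lies within one site. Möbius inversion finishes the proof. ∎

### 2.2 The instances

Fix $\gamma<1/8$. Apply Lemma 3 with $\alpha=\eta/100$ and $s=\lceil2/\gamma\rceil+1$. Put
$$N=\lfloor n/\log^2n\rfloor,\qquad \Delta=N^{1/4},\qquad q=N^{5/4-2\gamma},\qquad \tau^*=\frac{\log^2N}{\Delta}.$$
We show that $q$ queries do not suffice. Since $\gamma$ is arbitrary, this proves Theorem 1.

There are $N$ *blocks*, each with its own copy of the slots. Each block independently receives a type.

| type | probability | partition | $\varphi$ | $\psi$ |
|---|---|---|---|---|
| $A$ | $1/10$ | fine | $1$ | $\alpha$ |
| $D$ (decoy) | $\alpha/10$ | fine | $-1/9$ | $-1$ |
| $Z$ | $(9-\alpha)/10$ | coarse | $-1/9$ | $0$ |

For a random type,
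$$\mathbb E\varphi=0,\quad \mathbb E|\varphi|=\tfrac15,\quad \mathbb E\varphi^2=\tfrac19,\quad\text{and}\quad \mathbb E[f\psi]=0\ \text{ whenever } f(A)=f(D).\tag{2}$$
Let $K_\tau(\sigma,\sigma')=\varphi(\sigma)\varphi(\sigma')-\tau\psi(\sigma)\psi(\sigma')$. For $\tau\in\{0,\tau^*\}$, define the distribution $\mathcal D_\tau$ as follows.

1. Each of the $n$ points independently chooses a uniform block and a uniform slot.
2. Each pair of blocks is independently *proposed* with probability $\Delta/N$. Let $\Pi$ be the graph of proposals.
3. A proposal between types $\sigma,\sigma'$ is independently *retained* with probability $(1-K_\tau(\sigma,\sigma'))/2$.
4. Distinct points are at distance $n^{-2}$ if they share a site, at distance $1$ if their blocks are joined by a retained proposal, and at distance $2$ otherwise.

This is a metric. Points in one site have equal distances to all other points, and distances between sites lie in $\{1,2\}$.

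**Lemma 4.** With probability $1-o(1)$, the number $S$ of sites in $A$-blocks is $(1+o(1))aN/10$, and

- under $\mathcal D_0$, $\mathrm{TSP}\ge2S$;
- under $\mathcal D_{\tau^*}$, $\mathrm{TSP}\le(1+25\alpha)S$.

*Proof.* With probability $1-o(1)$, every slot is occupied, $S$ is as stated, and there are at most $11\alpha S$ other sites.

Under $\mathcal D_0$, no proposal between $A$-blocks is retained. So there are $S$ points at pairwise distance 2.

Under $\mathcal D_{\tau^*}$, pairs of $A$-blocks are joined independently with probability $\alpha^2\log^2N/(2N)$. This graph has a Hamilton cycle with probability $1-o(1)$ [Pó]. Go around the cycle $a$ times, using a new site of each block each time, and then visit the other sites. The cost is at most $S+22\alpha S+O(1)$. ∎

Since $(2-\eta)(1+25\alpha)\le2-\eta/2$, a $(2-\eta)$-estimator distinguishes the two distributions. It therefore suffices to show that the transcripts of any deterministic $q$-query algorithm have total variation distance $o(1)$.

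### 2.3 The shape of a transcript

We give the algorithm a stronger oracle. A query is a *hit* if the blocks of its two points are equal or adjacent in $\Pi$.

- The oracle says whether the query is a hit.
- On a hit it *exposes* both points. If their blocks differ, it also reveals whether the proposal was retained.
- It also exposes a point after that point's $\lceil N/(10\Delta)\rceil$-th query.

Exposing a point reveals the name of its block and which exposed points share its site. These answers determine the queried distance.

A block is *exposed* if it contains an exposed point, and *crowded* if it contains more than $s$ of them. The *discovered graph* $G$ consists of the exposed blocks and the proposals that were hit, rejected ones included.

Put $h=5N^{1/4-\gamma}$. A transcript is *good* if one can mark at most $h$ vertices of $G$ so that:

- deleting at most $h$ edges, each joining two marked vertices, leaves a forest;
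- every crowded block is marked or has a marked neighbor.

**Lemma 5.** Under $\mathcal D_0$, the transcript is good with probability $1-o(1)$.

*Proof.* With probability $1-o(1)$, $\Pi$ has maximum degree at most $2\Delta$. We use the following fact.

> $(*)$ Condition on such a $\Pi$, on the transcript so far, and on the blocks of all points except one unexposed point $z$. Then the block of $z$ is uniform on a set of at least $N/2$ blocks.

Indeed, the only constraints on it come from at most $\lceil N/(10\Delta)\rceil$ non-hits, and each excludes at most $2\Delta+1$ blocks.

*Exposed points.* Query counts cause $O(q\Delta/N)$ exposures. By $(*)$, a query involving an unexposed point is a hit with probability $O(\Delta/N)$. By Markov's inequality, with probability $1-o(1)$ at most $\mu=N^{1/2-2\gamma}\log N$ points are ever exposed. Below we count only queries that begin with at most $\mu$ exposed points.

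*Cycles.* Call an edge of $G$ *closing* if both its blocks were exposed before the query that discovered it. The other edges form a forest.

Condition on the blocks of all points, but not on $\Pi$. The first query between two given blocks finds a proposal with probability $\Delta/N$. At most $\mu^2$ such first queries involve two exposed blocks. So the expected number of closing edges is at most $\mu^2\Delta/N$, and with probability $1-o(1)$ there are at most $N^{1/4-2\gamma}$.

*Crowded blocks.* A *repeat* is the exposure of a new point in a block that was exposed before the current query. A crowded block has at least $s-1$ repeats. By $(*)$:

- the expected number of repeats caused by query counts is $O(\mu^2/N)=o(1)$;
- the expected number caused by hits between two unexposed points is $O(q\cdot\frac\mu N\cdot\frac\Delta N)=o(1)$.

Every other repeat comes from a query between an unexposed point $z$ and an exposed point $y$. Call such a query a *probe of $b$* if the block of $y$ equals $b$ or is currently adjacent to $b$ in $G$. If the query causes a repeat in $b$ without being a probe of $b$, then it discovers a closing edge at $b$.

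By $(*)$, each probe of $b$ causes a repeat in $b$ with conditional probability at most $2/N$. So the first $N^{1-\gamma}$ probes of $b$ cause at least $s-1$ repeats with probability at most $(2N^{-\gamma})^{s-1}=O(N^{-2})$. Thus, with probability $1-o(1)$, every crowded block meets a closing edge or has more than $N^{1-\gamma}$ probes.

*Marking.* Let $c(b)$ count the queries between an unexposed point and an exposed point of $b$, so $\sum_bc(b)\le q$. Root the forest. Mark $b$ if it meets a closing edge, or if the sum of $c$ over $b$ and its children is at least $N^{1-\gamma}/2$. This marks at most $4q/N^{1-\gamma}+2N^{1/4-2\gamma}\le h$ blocks.

An unmarked crowded block has more than $N^{1-\gamma}$ probes, and more than $N^{1-\gamma}/2$ of them must come from its parent. So its parent is marked. ∎

### 2.4 Comparing likelihoods

**Lemma 6.** Every good transcript $\omega$ satisfies $\Pr_{\tau^*}[\omega]\ge(1-14h\tau^*)\Pr_0[\omega]$.

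*Proof.* The blocks of the points and the graph $\Pi$ are independent of the types, slots and retention coins. So, up to a factor that does not depend on $\tau$, $\Pr_\tau[\omega]$ equals
$$\mathbb E_\sigma\Big[\prod_{b\in V(G)}f_b(\sigma_b)\prod_{bb'\in E(G)}\big(1\pm K_\tau(\sigma_b,\sigma_{b'})\big)\Big].\tag{3}$$
Here the types $\sigma_b$ are independent, the signs record retention, and $f_b(\sigma_b)$ is the probability of the site partition revealed in $b$. We always have $f_b(A)=f_b(D)$. By Lemma 3, $f_b$ is constant unless $b$ is crowded.

First, repeatedly average out unmarked, uncrowded vertices of degree at most 1. By (2), each contributes only its constant $f_b$.

Every remaining unmarked vertex of degree at most 1 is crowded, so it is a leaf attached to a marked vertex. Average it out too. Since $\mathbb E[f_b\psi]=0$, the result is a nonnegative function of its neighbor's type that does not depend on $\tau$.

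Now all unmarked vertices have degree at least 2. Set aside the at most $h$ exceptional edges. Suppressing the unmarked degree-2 vertices of the remaining forest leaves at most $2h$ vertices, so that forest consists of at most $2h$ paths. A crowded interior vertex of such a path is adjacent to one of its ends. Cut the paths at these vertices and restore the exceptional edges. This decomposes the graph into at most $7h$ paths whose interior vertices are uncrowded and have degree 2.

By (2), averaging out the interior of a path with $\ell$ edges gives a factor $1\pm K_\tau^{(\ell)}$. Here $K_\tau^{(\ell)}$ is the $\ell$-fold composition of the kernel under the type distribution.

We have $K_0^{(\ell)}(\sigma,\sigma')=9^{1-\ell}\varphi(\sigma)\varphi(\sigma')$. So every value of $1\pm K_0^{(\ell)}$ is either 0 or at least $8/9$. Also $|K_\tau-K_0|\le\tau$ and $\mathbb E_{\sigma'}|K_\tau(\sigma,\sigma')|\le1/2$. Telescoping gives
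$$|K_\tau^{(\ell)}-K_0^{(\ell)}|\le\ell\,2^{1-\ell}\tau\le\tau.$$
All factors are nonnegative, so $1\pm K_\tau^{(\ell)}\ge(1-2\tau)(1\pm K_0^{(\ell)})$ pointwise. Multiply over the paths and average over the remaining types. ∎

By Lemmas 5 and 6, the total variation distance is at most $o(1)+14h\tau^*=o(1)$. This proves Theorem 1. ∎

## 3. The algorithm

### 3.1 A gap problem

Fix an order on the points, and break ties between distances consistently. Let $T$ be the MST, $L$ its weight, and $d_T$ its path metric. Write $w(E)$ for the total length of a set $E$ of pairs. Fix
$$\beta=10^{-3},\qquad\theta=\beta/100,\qquad p=10^{-6}\theta,\qquad m=\lceil14/p\rceil,$$
and then a sufficiently small constant $\varepsilon>0$. Constants in $O(\varepsilon L)$ do not depend on $\varepsilon$.

Call the metric *tour-like* if $\mathrm{TSP}\le(1+\varepsilon)L$, and *tree-like* if $\mathrm{TSP}\ge(2-\varepsilon)L$. We build a test that answers TOUR in the first case and TREE in the second.

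This suffices. By [CS], in $\tilde O(n)$ time we get $\hat L\in[L,(1+\varepsilon/4)L]$ with probability $0.99$. Output $(2-\varepsilon)\hat L$ on TOUR and $2\hat L$ on TREE. Unless the test errs, the output lies in $[\mathrm{TSP},(2-\varepsilon/2)\mathrm{TSP}]$.

The test looks for dead ends of $T$. The main difficulty is to decide whether an apparent dead end has a cheap exit. Exits to a few popular clusters should not count, because a tour can use only a few of them.

A pair *covers* the edges on its path in $T$.

**Lemma 7 (cover advantage [CKT]).** In a tree-like metric, every set $E$ of pairs covers weight at most $w(E)+2\varepsilon L$.

*Proof.* Select each pair with probability $1/2$. Add each edge of $T$ once if an odd number of selected pairs cover it, and twice otherwise. The result is connected and Eulerian. If $E$ covers weight $W$, its expected length is $2L-W/2+w(E)/2$. This is at least $(2-\varepsilon)L$. ∎

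### 3.2 Clusters

The *clusters* at scale $t$ are the components of the graph of pairs at distance less than $t$. Let $c(t)$ be their number. They are the subtrees left by deleting the edges of $T$ of length at least $t$. Hence $L=\int_0^\infty(c(t)-1)\,dt$.

Draw $U$ uniformly from $[0,1)$. Use the $O(\log n)$ scales $t_i=(1+\theta)^{i+U}\hat L/n^2$ with $i\ge0$ and $t_i\le\hat L$. Clusters at different scales are treated as different objects. For every $r>0$ and every function $z\ge0$,
$$\sum_{t_i\le r}t_i\le\frac{2r}\theta,\qquad\sum_it_i(c(t_i)-1)\le\frac{2L}\theta,\qquad\mathbb E_U\sum_it_iz(t_i)\le\frac2\theta\int_0^\infty z(t)\,dt.\tag{4}$$

Fix a scale $t$, and put $g=3\hat L/t$ and $\rho=t/\log n$. Cutting a tour into intervals partitions $V$ into at most $g$ *cells* of diameter less than $t$. In particular, $c(t)\le g$.

For $C\subseteq V$, let $\mathrm{net}(C)$ be the maximal subset with pairwise distances above $\rho$ obtained greedily in the fixed order. Call $C$ *tame* if

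- $|\mathrm{net}(C)|\le\log^3n$;
- $\mathrm{net}(C)$ is connected by pairs of length less than $t$;
- $d(\mathrm{net}(C),V\setminus C)\ge t+3\rho$.

A tame set is a cluster, and it is at distance at least $t+2\rho$ from its complement. All other clusters are *wild*. The next two lemmas adapt techniques of [CRT, CS, MRTV].

**Lemma 8.** (a) In $\tilde O(n)$ time we can return the cluster of a given point if it is tame, and otherwise report that it is wild.

(b) With probability $1-o(1)$ over $U$, $\sum_it_i\cdot\#\{\text{wild clusters at scale }t_i\}=o(L)$.

*Proof.* (a) Start with $P=\{v\}$ for the given point $v$. While some point has distance in $(2\rho,t+2\rho)$ from $P$, add it and query all its distances. Give up if $|P|>\log^3n$. At the end, test whether $S=\{u:d(u,P)\le2\rho\}$ is tame.

Suppose $v$ lies in a tame cluster $C$. Then $P\subseteq C$, and the points of $P$ have distinct nearest points in $\mathrm{net}(C)$, so we do not give up. Finally $S\subseteq C$ and $d(S,V\setminus S)\ge t$, so $S=C$.

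(b) A cluster is tame if no edge of $T$ touching it has length in $[t-2\rho,t+3\rho)$ and its subtree weighs at most $\frac12\rho\log^3n$. By (4), failures of the first condition contribute $O(L/\log n)$ in expectation. Failures of the second contribute $O(L/\log^2n)$ per scale. Apply Markov's inequality. ∎

A *clock* is a Poisson process of rate 1. Its parameter is called *process time*.

**Lemma 9.** Let $\mathcal F$ be a family of clusters at scale $t$. Suppose that at cost $Q\ge n$ we can return the cluster of a point if it lies in $\mathcal F$, and otherwise reject. Given $S\subseteq V$, we can generate independent clocks for all clusters of $\mathcal F$ that meet $S$. The expected cost is $\tilde O(Q\min(|S|,g))$ per unit of process time.

*Proof.* Give each $v\in S$ a clock, and give each ring a uniform mark $\xi\in(0,1)$. Keep the ring for the cluster $C\ni v$ if $C\in\mathcal F$ and $\xi\le1/|C\cap S|$. This produces the required clocks.

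Before computing $C$, scan $S$ in random order. Discard the ring as soon as more than $1/\xi$ points at distance less than $t$ from $v$ have appeared.

Suppose $S$ has $b_v\ge1$ such points, counting $v$. We compute $C$ with probability $1/b_v$. The expected scan length is $\int_0^1O(n\min(1,1/(\xi b_v)))\,d\xi=\tilde O(n/b_v)$. Finally, each cell contributes at most 1 to $\sum_{v\in S}1/b_v$. ∎

### 3.3 An elimination process

Keep the scale $t$ fixed. For a tame cluster $C$, let
$$\Gamma(C)=\{v\notin C:\ d(v,\mathrm{net}(C))<(1+2\theta)t\}.$$
This set contains every outside point at distance less than $(1+\theta)t$ from $C$.

Tame clusters $C,C'$ are *weakly adjacent* if $C'$ meets $\Gamma(C)$ or $C$ meets $\Gamma(C')$. They are *adjacent* if both hold. An ordered adjacent pair $(C,C')$ is *narrow* if all of $C\cap\Gamma(C')$ lies within $\beta t/4$ of the first point of that set. Otherwise it is *wide*.

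All tame clusters start alive, and all the following clocks are independent.

- **Phase 1** lasts for process time $\tau_0=\min(p,\sqrt n/g)$. Each cluster has a clock. When the clock of a living cluster rings, it *fires* and kills all living clusters weakly adjacent to it.
- **Phase 2** lasts for process time $p$. Each ordered adjacent pair has a clock $C'\to C$. If it rings while both are alive, $C'$ kills $C$.

The phases are versions of the randomized vertex cover algorithms in [Ve] and [Pi].

**Lemma 10.** Each cluster takes part in at most 2 kills in expectation.

*Proof.* In either phase, a living cluster with $k$ living neighbors kills others at expected rate $k$ and dies at rate $k$. So its expected number of victims equals its probability of dying. ∎

**Lemma 11.** There is a procedure of cost $\tilde O(n^{3/2})$ that, given a tame $C$, simulates a fresh run of the process. It either times out or reports the fate of $C$, including its killer if it dies in Phase 2. The timeout probabilities, summed over $C$, are at most $g/\log^2n$.

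*Proof.* We simulate a prefix explicitly and the rest recursively, as in [MT]. The potential argument is in the spirit of [YYI, DMM].

Run Phase 1 using Lemma 9 with $S=V$, at expected cost $\tilde O(ng\tau_0)=\tilde O(n^{3/2})$. Maintain the union $D$ of the sets $\Gamma(C)$ over fired clusters. A tame cluster $C$ is dead exactly if it meets $D$ or $\Gamma(C)$ meets a fired cluster. This can be checked in $O(n)$ time.

For a point $v$, let $k_v$ be the number of living $C$ with $v\in\Gamma(C)\setminus D$. The point enters $D$ at rate $k_v$, so $\int_0^{\tau_0}\mathbb Ek_v\le1$. Since $k_v$ never increases, $\mathbb Ek_v\le1/\tau_0$ at the end of the phase. For a survivor $C$, put $a_C=\min(|\Gamma(C)\setminus D|,g)$. Then
$$\mathbb E\sum_Ca_C\le\min(n/\tau_0,\ g^2)\le g\sqrt n/p.\tag{5}$$

Condition on Phase 1, and consider only its survivors. Every survivor adjacent to $C$ meets $\Gamma(C)\setminus D$, so there are at most $a_C$ of them. Generate the clocks into $C$ on demand by applying Lemma 9 to this set. Discard rings of dead or nonadjacent clusters, and store the others. The expected cost per unit of process time is some $\kappa_C=\tilde O(na_C)$.

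To decide whether $C$ is alive just before time $\tau$, go through its incoming rings before $\tau$ in increasing order. For a ring $C'\to C$ at time $\tau'$, recursively decide whether $C'$ is alive just before $\tau'$. Stop at the first positive answer.

Let $Q_C(\tau)$ be the cost of this call, charging again for any stored work. Then $Q_C(0)=\tilde O(n)$, and $Q_C$ is constant after $C$ dies. While $C$ lives, $Q_C$ grows at expected rate
$$J_C=\kappa_C+\sum_{C'\text{ adjacent to }C}Q_{C'}.$$
Let $\Phi=\sum_{C\text{ alive}}J_C$, and consider a living $C$ with $k$ living neighbors. The growth of $Q_C$ increases $\Phi$ at expected rate $kJ_C$. The death of $C$ decreases $\Phi$ at expected rate $kJ_C$. Hence $\mathbb E\Phi(\tau)=\Phi(0)=\tilde O(n\sum_Ca_C)$, and
$$\sum_C\mathbb EQ_C(p)\le\tilde O(ng)+p\,\Phi(0).$$

By (5), the expected costs including Phase 1, summed over all tame $C$, total $g\cdot\tilde O(n^{3/2})$. Time out at $\log^2n$ times this $\tilde O(n^{3/2})$ bound, and apply Markov's inequality. ∎

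Call one run of this procedure a *trial* at $C$. Its *penalty* is

- $1/p$ if it times out, or reports a Phase 2 killer $C'$ with $(C,C')$ wide;
- $1$ if it reports any other death;
- $0$ otherwise.

Let $\mathrm{pen}(C)$ be the expected penalty. Our first statistic is
$$X=\sum_it_i\sum_{C\text{ tame at scale }t_i}\mathrm{pen}(C).$$
The random *list* $\Lambda(C)$ consists of the Phase 2 killers $C'$, with $(C,C')$ narrow, reported in $m$ independent trials at $C$.

**Lemma 12.** If $C,C'$ are adjacent and $\mathrm{pen}(C),\mathrm{pen}(C')\le1/10$, then $C'\in\Lambda(C)$ with probability at least $0.999$.

*Proof.* Both clusters survive the process with probability at least $0.8$. If they do, neither Phase 2 clock between them rang. So with probability at least $0.8$, the other clocks are such that both survive when these two are silenced.

Independently, with probability $(1-e^{-p})e^{-p}\ge0.9p$, the clock $C'\to C$ rings and $C\to C'$ does not. When both events occur, $C'$ kills $C$.

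A timeout has probability at most $p/10$, so a trial reports $C'$ with probability at least $p/2$. The pair is narrow, since otherwise $\mathrm{pen}(C)\ge1/2$. Finally, $(1-p/2)^m<0.001$. ∎

### 3.4 Dead ends and the test

Make each point a *root* independently with probability $n^{-1/4}$, and let $R$ be the set of roots. Let $F$ be the MST after contracting $R$, viewed as a forest directed towards $R$. For $y\notin R$, let $y^+$ be its parent and $w_y=d(y,y^+)$.

The pair $yy^+$ is the shortest pair leaving the set of descendants of $y$, so $F\subseteq T$. Conversely, the shortest pair leaving any root-free set belongs to $F$. Define
$$Z_y=\{u:\ d(u,y)<d(y,R),\ \text{and the }F\text{-path from }u\text{ to }R\text{ contains }y\}.$$
This set contains $y$ and no root. For $u\in Z_y$, let $\ell_y(u)$ be the length of the $F$-path from $u$ to $y^+$. For fixed $u$ these paths are nested, so
$$\sum_{y:\ u\in Z_y,\ \ell_y(u)\le r}w_y\le r.\tag{6}$$

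Call $y$ *stiff* if $d(u,v)\ge(1-\theta)\ell_y(u)$ for all $u\in Z_y$ and $v\notin Z_y$.

Call $y$ *blocked* if, at some scale $t$, its cluster $C$ is tame and there are $C'\in\Lambda(C)$, $u\in C\cap Z_y$ and $v\in C'\setminus Z_y$ with
$$y^+\notin C',\qquad d(u,v)<(1+\theta)t,\qquad\ell_y(u)\ge\beta t.\tag{7}$$

Our second statistic is
$$Y=\sum_{y\text{ stiff}}w_y\Pr[y\text{ is not blocked}],$$
where the probability is over the lists.

The third is the Held–Karp value $K$ of $R$. This is the minimum of $\sum_fd(f)x_f$ over vectors $x\ge0$ on pairs of $R$ that give every cut of $R$ value at least 2. We have $K\le\mathrm{TSP}$.

**Lemma 13.** With probability at least $0.98$, in $\tilde O(n^{3/2})$ time we obtain $\hat K\in[K,1.01K]$, $\hat X=X\pm o(L)$ and $\hat Y=Y\pm o(L)$.

*Proof.* Let $s=\lceil3n^{1/4}\ln n\rceil$. With probability $1-o(1)$ we have $|R|\le2n^{3/4}$, and every point has a root both among its $s$ nearest points and among the first $s$ points that Prim's algorithm reaches from it. Assume this.

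*Estimating $K$.* Query all pairs in $R$. Chekuri and Quanrud [CQ] approximate the Held–Karp value within any fixed factor above 1, with high probability, in time near-linear in the number of pairs.

*Estimating $X$.* At each scale, run Lemma 9 on the tame clusters, with $S=V$, for process time $(\log n)/g$. For each ring, make a trial at its cluster and add $3\hat L/\log n$ times the penalty. The total is a compound Poisson variable with mean $X$, and $X=O(L)$ by (4). Its terms are $O(L/\log n)$, so its variance is $o(L^2)$.

*Evaluating one point $y$.* Prim's algorithm, run from $u$ until it first reaches a root, uses only edges of $F$. So it finds the $F$-path of $u$ in $O(ns)$ time. At most $s$ points are closer to $y$ than $R$ is. Hence we can find $Z_y$ and $\ell_y$, and test stiffness, in $O(ns^2)=\tilde O(n^{3/2})$ time. Testing (7) with fresh lists takes $O(\log n)$ trials.

*Estimating $Y$.* By the two cut properties of $F$, the root-free clusters at scale $t$ are subtrees of $F$, and their top vertices are exactly the points $y$ with $w_y\ge t$. Prim's algorithm recognizes these clusters in $O(ns)$ time.

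At each scale, run Lemma 9 on this family, with $S=V$, for process time $(\log n)/g$. For each ring, evaluate the top vertex $y$. If it is stiff and not blocked, add
$$\frac{3\hat L}{\log n}\cdot\frac{w_y}{\sum_{t_i\le w_y}t_i}.$$
The mean of the total is $Y$, apart from edges shorter than $t_0$, which weigh $o(L)$ in all. The terms are again $O(L/\log n)$.

Chebyshev's inequality gives both error bounds. The expected number of rings kept is $O(\log^2n)$, so the expected cost is $\tilde O(n^{3/2})$. Abort at 100 times this bound. ∎

**The test.**

1. If $\hat K>1.1\hat L$, answer TREE.
2. Otherwise, if $\hat X>10^{-4}\hat L$, answer TOUR.
3. Otherwise, answer TREE if $\hat Y>0.08\hat L$, and TOUR if not.

### 3.5 Tree-like metrics

In this subsection the metric is tree-like. Two distinct clusters $C,C'$ at scale $t$ form a *shortcut* if there are $u\in C$ and $v\in C'$ with
$$d(u,v)<(1+2\theta)t\qquad\text{and}\qquad d_T(u,v)\ge(1+\beta/8)t.$$

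**Lemma 14.** There are sets $\mathcal K_i$ of clusters such that $\mathcal K_i$ meets every shortcut at scale $t_i$ and $\sum_it_i|\mathcal K_i|=O(\varepsilon L)$.

*Proof.* At each scale take a maximal matching of shortcuts, and let $\mathcal K_i$ consist of its endpoints.

Consider a matched shortcut $f=\{C,C'\}$ at scale $t_f$, with points $u,v$ as above. The edges of the $u$–$v$ path in $T$ that touch $C\cup C'$ form at most two subpaths. Either they are the whole path, or they include two edges of length at least $t_f$. So they weigh at least $(1+\beta/8)t_f$. Each has length at most $d(u,v)$, since $T$ is an MST. Taking them in order until this weight is reached gives a union $S_f$ of at most two paths with
$$(1+\beta/8)t_f\le w(S_f)\le3t_f.$$

At a scale $t_j\le t_f$, the set $S_f$ touches at most $2+|\{e\in S_f:d(e)\ge t_j\}|$ clusters. Each of them belongs to at most one matched shortcut at that scale. By (4),
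$$\sum_{f':\,t_{f'}\le t_f}w(S_f\cap S_{f'})\le\sum_{t_j\le t_f}3t_j\big(2+|\{e\in S_f:d(e)\ge t_j\}|\big)\le\frac{30t_f}\theta.$$

Select the pair $uv$ of each matched shortcut independently with probability $\pi=\theta^2/6$. By inclusion–exclusion, the expected covered weight minus the expected selected length is at least
$$\sum_f\pi t_f\Big(\frac\beta8-2\theta-\frac{30\pi}\theta\Big)\ge5\theta\pi\sum_ft_f.$$
Lemma 7 bounds this by $2\varepsilon L$. ∎

**Lemma 15.** $X\le10^{-5}L$.

*Proof.* Suppose weakly adjacent clusters $C,C'$ do not form a shortcut. Then the tree path between them has only one edge of length at least $t$, so an edge $ab$ of $T$, with $a\in C$, joins them. Also, every point of $C\cap\Gamma(C')$ is within $\beta t/8$ of $a$, so the pair is not wide.

There are at most $c(t)-1$ such pairs. Each produces a kill with probability at most $2\tau_0+2p\le4p$. By Lemma 10, shortcuts at scale $t_i$ produce at most $2|\mathcal K_i|$ kills in expectation. By Lemma 11, timeouts contribute $O(L/\log n)$ to $X$. Hence
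$$X\le\frac{8pL}\theta+\frac2p\sum_it_i|\mathcal K_i|+o(L)\le10^{-5}L.\qquad∎$$

**Lemma 16.** If $K\le1.11L$, then $Y\ge0.12L$.

*Proof.* Call an edge of $T$ *hanging* if one of its sides has no root. Such an edge is some $yy^+\in F$, and its root-free side $T_y$ is the set of descendants of $y$.

*Hanging edges weigh at least $0.4L$.* Let $x$ attain $K$. Select each pair $f$ of roots independently with probability $1-e^{-x_f/20}$. The expected selected length is at most $K/20$. Every non-hanging edge is covered with probability at least $1-e^{-0.1}>0.095$. By Lemma 7, these edges weigh at most $(K/20+2\varepsilon L)/0.095\le0.6L$.

*Loose edges weigh $O(\varepsilon L)$.* Call a hanging edge $yy^+$ *loose* if $d(u,v)<(1-\theta)d_T(u,y^+)$ for some $u\in T_y$ and $v\notin T_y$. Process the loose edges from the top down. For each one not yet on a chosen path, choose the path from $y^+$ down to $u$ and select the pair $uv$.

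The chosen paths are edge-disjoint, contain all loose edges, and are covered by their pairs. By Lemma 7, they weigh at most $2\varepsilon L/\theta$.

*Many subtrees are fully visible.* Partition the hanging edges into downward paths, continuing each edge along a longest route to a leaf. From each path remove the loose edges at its top. If anything remains, let $\ell$ be its length.

Consider a vertex $y$ on the remainder within path distance $\ell/3$ of the leaf. All of $T_y$ is within $\ell/3$ of $y$. The top edge of the remainder is not loose, so $d(y,R)\ge(1-\theta)\cdot2\ell/3>\ell/3$. Therefore $Z_y=T_y$. The parent edges of these vertices weigh at least $\ell/3$.

Let $W$ be the set of $y$ such that $yy^+$ is hanging and not loose, and $Z_y=T_y$. All these points are stiff, and $\sum_{y\in W}w_y\ge0.4L/3-O(\varepsilon L)$.

*Few points of $W$ are blocked.* Suppose $y\in W$ is blocked through $(C,C')$ at scale $t$, with $u,v$ as in (7). The tree path from $u$ to $v$ passes through $y^+\notin C'$ and later enters $C'$. Hence $d_T(u,v)\ge\ell_y(u)+t\ge(1+\beta)t$, so $\{C,C'\}$ is a shortcut.

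Let $u_0$ be the first point of $C\cap\Gamma(C')$. Narrowness gives $d(u,u_0)\le\beta t/4<(1-\theta)\ell_y(u)$. Stiffness then forces $u_0\in Z_y$, and also
$$\ell_y(u_0)\le d(u_0,v)/(1-\theta)\le2t.$$
By (6), the ordered pair $(C,C')$ blocks weight at most $2t$.

By Lemma 10, the lists at scale $t_i$ contain at most $2m|\mathcal K_i|$ shortcuts in expectation. So the expected blocked weight in $W$ is at most $4m\sum_it_i|\mathcal K_i|=O(\varepsilon L)$. ∎

Thus the test answers TREE. If it passes step 1, then $K\le1.11L$. Lemma 15 takes it past step 2, and Lemma 16 decides step 3.

### 3.6 Tour-like metrics

Now let the metric be tour-like, and fix an optimal tour. Let $k(t)$ count its edges of length at least $t$, and put $z(t)=k(t)-c(t)+1\ge0$. Then $\int_0^\infty z(t)\,dt=\mathrm{TSP}-L\le\varepsilon L$.

By (4), with probability $0.99$ over $U$ we have $\sum_it_iz(t_i)=O(\varepsilon L)$. Assume this, and assume the conclusion of Lemma 8(b).

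**Lemma 17.** If $X\le2\cdot10^{-4}L$, then $Y\le0.04L$.

*Proof.* Let $\mathcal B_i$ be the set of clusters at scale $t_i$ that are wild or have $\mathrm{pen}>1/10$. Then $\sum_it_i|\mathcal B_i|\le10X+o(L)$.

At each scale, fix $c(t_i)-1$ tour edges that form a spanning tree on the clusters. Draw all lists. Call a tour edge of length in $[t_i,(1+\theta)t_i)$ *regular* if

1. it belongs to the spanning tree at scale $t_i$;
2. its two clusters $C,C'$ lie outside $\mathcal B_i$;
3. $C'\in\Lambda(C)$ and $C\in\Lambda(C')$.

All other tour edges, including those shorter than $t_0$, are *irregular*.

*Irregular edges are short in total.* At scale $t_i$, at most $z(t_i)$ edges fail condition 1. If there are at least two clusters, the tour crosses the boundary of each at least twice. So the number of tour edges between clusters that touch $\mathcal B_i$ is at most
$$2k(t_i)-2\big(c(t_i)-|\mathcal B_i|\big)\le2z(t_i)+2|\mathcal B_i|.$$
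An edge satisfying conditions 1 and 2 joins adjacent clusters. By Lemma 12, it fails condition 3 with probability at most $0.002$. So the expected length of the irregular edges is at most
$$nt_0+(1+\theta)\sum_it_i\big(3z(t_i)+2|\mathcal B_i|\big)+0.002\,\mathrm{TSP}\le0.01L.$$

*Charging.* Call a regular edge $uv$, with scale $t$ and clusters $C,C'$, a *twin* of $y$ if $yy^+$ also joins $C$ and $C'$. In that case $yy^+$ lies on the tree path from $u$ to $v$, so $t\le w_y\le d(u,v)<(1+\theta)t$. Thus $y$ determines both the scale and the two clusters. By condition 1, $y$ has at most one twin.

The tour crosses the boundary of each $Z_y$ at least twice. For every stiff unblocked $y$, charge $w_y$ to a crossing edge that is not its twin. Fix an orientation $(u,v)$ of a tour edge, and consider the charges from points $y$ with $u\in Z_y$ and $v\notin Z_y$.

By stiffness, all these points have $\ell_y(u)\le d(u,v)/(1-\theta)$. By (6), their total charge is at most $1.5\,d(u,v)$.

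If the edge is regular, with scale $t$, $u\in C$ and $v\in C'$, we get a better bound from three cases.

- Points with $\ell_y(u)<\beta t$ contribute at most $\beta t$, by (6).
- If $y\notin C$, then on the $F$-path of $u$ the edge $yy^+$ comes after the first edge leaving $C$, which has length at least $t$. These points contribute at most $(1+\theta)t/(1-\theta)-t\le\beta t$.
- If $y\in C$ and $\ell_y(u)\ge\beta t$, then $y^+\in C'$, since otherwise (7) would block $y$. So $uv$ is the twin of $y$ and is not charged.

Summing over both orientations of every tour edge and taking expectations gives
$$Y\le4\beta\,\mathrm{TSP}+3\cdot0.01L\le0.04L.\qquad∎$$

Thus the test answers TOUR. It passes step 1 because $K\le(1+\varepsilon)L$. If it also passes step 2, then $X\le2\cdot10^{-4}L$, and Lemma 17 decides step 3.

The failure probabilities sum to less than $1/3$. This proves Theorem 2 with $\delta=\varepsilon/2$. ∎

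## References

- [AB] A. Azarmehr, S. Behnezhad. Metric TSP in sublinear time: breaking two approximation. arXiv:2611.04283, 2026.
- [BRRS] S. Behnezhad, M. Roghani, A. Rubinstein, A. Saberi. Sublinear algorithms for TSP via path covers. ICALP 2024.
- [CKK] Y. Chen, S. Kannan, S. Khanna. Sublinear algorithms and lower bounds for metric TSP cost estimation. ICALP 2020.
- [CKT] Y. Chen, S. Khanna, Z. Tan. Sublinear algorithms and lower bounds for estimating MST and TSP cost in general metrics. ICALP 2023.
- [CQ] C. Chekuri, K. Quanrud. Approximating the Held–Karp bound for metric TSP in nearly-linear time. FOCS 2017.
- [CRT] B. Chazelle, R. Rubinfeld, L. Trevisan. Approximating the minimum spanning tree weight in sublinear time. SIAM J. Comput., 2005.
- [CS] A. Czumaj, C. Sohler. Estimating the weight of metric minimum spanning trees in sublinear time. SIAM J. Comput., 2009.
- [DMM] M. Dalirrooyfard, K. Makarychev, S. Mitrović. Pruned Pivot: correlation clustering algorithm for dynamic, parallel, and local computation models. ICML 2024.
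- [MRTV] S. Mahabadi, M. Roghani, J. Tarnawski, A. Vakilian. Tight bounds for sublinear metric Steiner tree. arXiv:2611.11986, 2026.
- [MT] S. Mahabadi, J. Tarnawski. Improved sublinear algorithms for maximal independent set and metric Steiner forest. arXiv:2610.06053, 2026.
- [Pi] L. Pitt. A simple probabilistic approximation algorithm for vertex cover. Technical report, Yale University, 1985.
- [Pó] L. Pósa. Hamiltonian circuits in random graphs. Discrete Math., 1976.
- [PR] M. Parnas, D. Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. Theoret. Comput. Sci., 2007.
- [RRSS] S. Raskhodnikova, D. Ron, A. Shpilka, A. Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. SIAM J. Comput., 2009.
- [Ve] N. Veldt. Growing a random maximal independent set produces a 2-approximate vertex cover. SOSA 2024.
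- [YYI] Y. Yoshida, M. Yamamoto, H. Ito. An improved constant-time approximation algorithm for maximum matchings. STOC 2009.
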